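\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[OT2,T1]{fontenc}
\usepackage[french,english]{babel}

\numberwithin{equation}{section}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\res}{res}

\begin{document}

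\title[$3$-Selmer groups of twists of the Fermat curve]{Moments of the $3$-Selmer groups of twists of the Fermat elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\selectlanguage{french}
\begin{abstract}
Nous calculons tous les moments de l'ordre du $3$-groupe de Selmer des courbes $y^2=x^3+16N^2$, isog\`{e}nes aux courbes $x^3+y^3=N$. Nous d\'{e}terminons ensuite l'ordre moyen de ce groupe dans toute famille de tordues cubiques sur $\Q$, et nous montrons que tous les moments exponentiels du rang y sont born\'{e}s.
\end{abstract}
\selectlanguage{english}
\begin{abstract}
We compute all moments of the order of the $3$-Selmer group of the curves $y^2=x^3+16N^2$, which are isogenous to the curves $x^3+y^3=N$. They agree with the model of Poonen and Rains, and the average order is $12$. We then find the asymptotic average order of the $3$-Selmer group in every cubic twist family over $\Q$, confirming the rate of growth expected by Alp\"{o}ge, Bhargava and Shnidman. In every such family, we also show that all exponential moments of the rank are bounded.
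\end{abstract}

\section{Introduction and main results}

The problem of deciding which integers are sums of two rational cubes occupied Euler, Sylvester and Selmer. A cube-free integer $N>2$ is such a sum precisely when the cubic twist
$$C_N: x^3+y^3=N$$
of the Fermat elliptic curve has positive rank. The rank of an elliptic curve $E/\Q$ is bounded by descent, through the exact sequence
$$0\to E(\Q)/3E(\Q)\to \Sel_3(E)\to \Sha(E)[3]\to 0.$$
Much is now known when the bound given by descent is small. Burungale and Flach \cite{BF} proved the Birch--Swinnerton-Dyer formula for $C_N$ when $L(C_N,1)\neq 0$. Sylvester's conjecture was proved by Yin \cite{Yin} and Burungale--Tian \cite{BT}. It has also been announced \cite{OA} that a curve whose $3^\infty$-Selmer group has corank at most one has that same analytic and algebraic rank (see \cite{BT2} for an exposition). It is therefore important to know how large these Selmer groups are as $N$ varies.

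For the curves $C_N$, the difficulty comes from the Tamagawa numbers. Let $r(N)$ be the number of primes $q\equiv 2\bmod 3$ dividing $N$. Put $t(N)=1$ if $N\equiv\pm1\bmod 9$, $t(N)=-1$ if $\ord_3(N)=1$, and $t(N)=0$ in all other cases. In her study of the $3$-divisibility of $L(C_N,1)$, Kezuka \cite{Ke} showed that
\begin{equation}\label{kez}
\dim_{\F_3}\Sha(C_N)[3]\geq r(N)-t(N)-1-\rank(C_N).
\end{equation}
Thus $\Sel_3(C_N)$ is usually large. The natural object is instead the $3$-Selmer group of the isogenous curve
$$E_N': y^2=x^3+16N^2.$$
It is obtained from the large group given by descent by $3$-isogeny on passing to the kernel of the Cassels--Tate pairing. In the model of Poonen and Rains \cite{PR}, the $k$th moment of the order of a $3$-Selmer group is $\prod_{i=1}^k(1+3^i)$. In the same model, a curve of root number $(-1)^\nu$ has $3$-Selmer rank $\nu$ with probability
$$\delta(\nu)=3^{-\nu(\nu-1)/2}\prod_{i=1}^{\nu}(1-3^{-i})^{-1}\prod_{i\geq 1}(1-3^{1-2i}).$$
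The curve $E'_N$ has a rational point of order $3$, which adds one to its Selmer rank.\\

Let $\mc{D}(X)$ be the set of cube-free positive integers up to $X$, and let $\mc{D}^{\pm}(X)$ be the subset on which the root number $\epsilon(C_N/\Q)$ is $\pm1$. In Section \ref{secmom} we prove the following.

\begin{thm}\label{m1}
Fix a sign $\pm$ and $\e>0$.
\begin{enumerate}
\item For every integer $k\geq 1$, we have
$$\frac{1}{\#\mc{D}^\pm(X)}\sum_{N\in\mc{D}^\pm(X)}\left(\#\Sel_3(E'_N)\right)^k=3^k\prod_{i=1}^k(1+3^i)+O_{k,\e}\left((\log X)^{-\frac13+\e}\right).$$
\item If $\nu\geq 0$ and $(-1)^\nu=\pm1$, the proportion of $N\in\mc{D}^\pm(X)$ with $\dim\Sel_3(E_N')=\nu+1$ is $\delta(\nu)+O_{\nu,\e}((\log X)^{-1/3+\e})$.
\end{enumerate}
\end{thm}

The first three moments are $12$, $360$ and $30240$.

\begin{remark}
The limit in (2) is a theorem of Koymans and Smith \cite{KS}, proved by means of a trilinear large sieve for R\'{e}dei symbols. We give a different proof, which saves a power of $\log X$. A limiting distribution gives no upper bound for moments, and here the groups on which the pairing is defined have average order of size $\log X$. The moments for descent by $3$-isogeny were computed by Chan \cite{Ch}, and we use her theorem.
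\end{remark}

More generally, for a non-zero integer $d$ we consider the cubic twist family
$$E_{d,n}: y^2=x^3+dn^2,$$
so that $C_N\simeq E_{-432,N}$ and $E_N'=E_{16,N}$. Alp\"{o}ge, Bhargava and Shnidman \cite{ABS} showed that the average order of $\Sel_2(E_{d,n})$ is $3$. They also showed that the average order of $\Sel_3(E_{d,n})$ is infinite when $d$ is not a square. Outside two exceptional families, they expected it to grow like $(\log X)^{1/3}$ \cite[Section 9]{ABS}. We settle all cases in Section \ref{secav}.

\begin{thm}\label{m2}
Let $d\neq 0$. There is a constant $c_d>0$ such that, as $X\to\infty$,
$$\frac{1}{\#\mc{D}(X)}\sum_{n\in\mc{D}(X)}\#\Sel_3(E_{d,n})\sim\left\{\begin{array}{ll}
12&\mbox{if $d$ is a square}\\
c_d\log X&\mbox{if $-3d$ is a square}\\
c_d(\log X)^{1/3}&\mbox{otherwise.}
\end{array}\right.$$
\end{thm}

Even where these averages diverge, large ranks are very rare.

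\begin{thm}\label{m3}
There is an absolute constant $c>0$ such that, for all $d\neq 0$, $X\geq 3$ and $\nu\geq 0$,
$$\#\{n\in\mc{D}(X):\rank(E_{d,n})\geq\nu\}\ll_d X\exp\left(-c\,\nu\min(\nu,\log\log X)\right).$$
In particular, $A^{\rank(E_{d,n})}$ has bounded average for every $A\geq 1$. The same holds for the corank of the $3^\infty$-Selmer group.
\end{thm}

\begin{remark}
The result of \cite{ABS} on $2$-Selmer groups gives the bound $O(2^{-\nu}X)$. Exponential moments of ranks of quadratic twists were bounded by Smith \cite{Sm2}. As explained in \cite{KS}, the large isogeny Selmer groups obstruct his methods for cubic twists over $\Q$.
\end{remark}

This makes precise the relation between $\Sha(C_N)[3]$ and the inert primes which is suggested by \eqref{kez}.

\begin{cor}\label{corsha}
For every $A\geq1$, the average of $A^{|\dim\Sha(C_N)[3]-r(N)|}$ over $\mc{D}(X)$ is bounded independently of $X$.
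\end{cor}

To prove these theorems, we write $n=Mp$ with $p$ the largest prime factor of $n$, and vary $p$ alone. In Section \ref{secct} we show that the Cassels--Tate pairing is then governed by the Frobenius element of $p$ in a field depending on $M$. Smith \cite{Sm1} found such fields for quadratic twists, and the link between cubic twists and R\'{e}dei symbols is due to \cite{KS}. Our fields are too large for the known unconditional forms of the Chebotarev theorem. However, a given moment involves only Artin representations whose images have bounded order, and in Section \ref{seccheb} we show that all but very few of these satisfy a strong prime number theorem.

For fixed $M$, the same fields give a result of the type proved for $M=2$ by Satg\'{e} \cite{Sa}.

\begin{thm}\label{m4}
Let $M$ be a cube-free positive integer prime to $3$. The primes $q\equiv 2\bmod 3$ with $\epsilon(C_{Mq}/\Q)=-1$ have positive density. Among them, those for which $\Sel_{3^\infty}(C_{Mq})$ has corank one have lower density at least $\delta(0)\delta(1)>0.61$.
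\end{thm}

Granting the theorem announced in \cite{OA}, $Mq$ is a sum of two rational cubes for each such $q$. None of our proofs uses \cite{OA}. We stress that our results stop at the second descent, and do not give the finiteness of $\Sha$ for any curve of Selmer corank at least two.

\section{The Cassels--Tate pairing for twists by a prime}\label{secct}

From now on we fix $d\neq 0$, and implied constants may depend on $d$. We write $\omega(n)$ for the number of distinct prime factors of $n$, and $P^+(n)$ for the largest one. We write $\sigma_p$ for a Frobenius element at $p$, and put $e(x)=\exp(2\pi ix/3)$ for $x\in\F_3$. Let
$$F=\Q(\sqrt d,\sqrt{-3}),\qquad E=E_{d,n},\qquad E'=E_{-27d,n}.$$
There is a $3$-isogeny $\phi:E\to E'$, with dual $\hat\phi$. The twisting maps $(x,y)\mapsto(n^{2/3}x,ny)$ commute with these isogenies. They identify the kernels $W=E[\phi]$ and $W'=E'[\hat\phi]$ with Galois modules which do not depend on $n$, and on which $G_F$ acts trivially. Replacing $d$ by $-27d$ interchanges the primed and unprimed objects.

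Let $\mc{K}_v\subset H^1(\Q_v,W)$ and $\mc{K}_v'\subset H^1(\Q_v,W')$ be the local Kummer images. By Tate duality, they are exact annihilators of each other. Let
$$S(n)\subset H^1(\Q,W),\qquad S'(n)\subset H^1(\Q,W')$$
be the Selmer groups which they define. The Cassels--Tate pairing gives an alternating form $\langle\ ,\ \rangle_n$ on $S(n)$ with values in $\frac13\Z/\Z=\F_3$. Its radical $R(n)$ is the image of $\Sel_3(E')$ (see \cite{Ca} or \cite[Section 1.3]{KS}). We define $R'(n)\subset S'(n)$ in the same way. There is thus an exact sequence
$$0\to W'(\Q)/\phi(E(\Q)[3])\to S(n)\to\Sel_3(E)\to R'(n)\to 0.$$
If $n$ is cube-free and has a prime factor not dividing $6d$, then $E(\Q)[3]\subset W$ by Lemma \ref{local}. Hence, for all but finitely many cube-free $n$,
\begin{equation}\label{sel3}
\#\Sel_3(E)=\frac{\#S(n)\,\#R'(n)}{\#W'(\Q)},\qquad \#\Sel_3(E')=\frac{\#S'(n)\,\#R(n)}{\#W(\Q)}.
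\end{equation}

The group $R(n)$ contains every class whose image in $\Sha(E)$ lies in the maximal divisible subgroup, and similarly for $R'(n)$. The orders of $E'(\Q)/\phi E(\Q)$ and $E(\Q)/\hat\phi E'(\Q)$ have product $3^{\rank(E)}\#W(\Q)\#W'(\Q)$. Also, $\phi$ and $\hat\phi$ are surjective on the divisible subgroups. It follows that
\begin{equation}\label{corank}
\corank\Sel_{3^\infty}(E)+\dim W(\Q)+\dim W'(\Q)\leq \dim R(n)+\dim R'(n).
\end{equation}

Given $M\geq 1$, let $\Sigma$ consist of $\infty$ and the primes dividing $6dM$. Let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$. Let $F_M$ be the maximal abelian extension of $F$ of exponent $3$ unramified outside $\Sigma$. It is Galois over $\Q$, and Kummer theory gives $[F_M:\Q]\ll 81^{\omega(M)}$. Each prime not dividing $6d$ adds at most one dimension to $H^1(G_\Sigma,W)$, so
\begin{equation}\label{trivial}
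\dim S(n)\leq\omega(n)+O(1).
\end{equation}

We call two primes $p,p'\notin\Sigma$ \emph{$M$-equivalent} if they have the same Frobenius class in $\Gal(F_M/\Q)$. For $p\notin\Sigma$, we put
$$V_{M,p}=\{a\in S(Mp):\res_p(a)=0\}\subset H^1(G_\Sigma,W).$$
We fix a non-zero bilinear map $W\times W\to\F_3$. It is Galois equivariant, since $G_\Q$ acts on $W$ by $\pm1$.

\begin{lem}\label{lemV}
If $p$ and $p'$ are $M$-equivalent, then $p'/p$ is a cube in $\Q_v$ for all $v\in\Sigma$, and $V_{M,p}=V_{M,p'}$. Moreover, $a\cup b=0$ in $H^2(G_\Sigma,\F_3)$ for all $a,b\in V_{M,p}$.
\end{lem}

\begin{proof}
The field $F_M$ contains $\Q(\mu_9)$, and the cubic subfield of $\Q(\mu_\ell)$ for each $\ell\equiv1\bmod 3$ in $\Sigma$. This gives the first claim, and shows that the local conditions in $\Sigma$ are the same for $Mp$ and $Mp'$. A cocycle $a:G_\Sigma\to W$ factors through $\Gal(F_M/\Q)$, and its class is trivial at $p$ if and only if $a(\sigma_p)\in(\sigma_p-1)W$. This gives the second claim.

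By Poitou--Tate duality, the kernel of $H^2(G_\Sigma,\F_3)\to\bigoplus_{v\in\Sigma}H^2(\Q_v,\F_3)$ is dual to the group of $\Sigma$-units, modulo cubes, which are cubes at every $v\in\Sigma$. This group is trivial, so we may check the last claim locally. If $\mu_3\not\subset\Q_v$, then $H^2(\Q_v,\F_3)=0$. Otherwise $E$ and $E'$ are isomorphic over $\Q_v$, by a map taking $W$ to $W'$ and hence $\mc{K}_v$ to $\mc{K}_v'$. Thus $\mc{K}_v$ annihilates itself.
\end{proof}

Represent $a,b\in V_{M,p}$ by cocycles. By the lemma, there is a continuous function $\gamma_{a,b}:G_\Sigma\to\F_3$ with $d\gamma_{a,b}=a\cup b$, that is,
\begin{equation}\label{gamma}
\gamma_{a,b}(\sigma\tau)=\gamma_{a,b}(\sigma)+\gamma_{a,b}(\tau)-a(\sigma)\cdot\sigma b(\tau).
\end{equation}
Suppose that $\tau$ fixes $F$ and $a(\tau)=b(\tau)=0$. The same is then true of every conjugate $\tau'=\sigma\tau\sigma^{-1}$. Applying \eqref{gamma} to $\sigma\tau=\tau'\sigma$ gives
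\begin{equation}\label{conj}
\gamma_{a,b}(\sigma\tau\sigma^{-1})=\gamma_{a,b}(\tau).
\end{equation}
This applies to $\tau=\sigma_p^2$, since $a$ and $b$ are coboundaries at $p$ and $\sigma_p^2$ fixes $F$.

\begin{prop}\label{variation}
There is a sign $\theta_d=\pm1$, depending only on $d$, such that for $M$-equivalent primes $p,p'$ and $a,b\in V_{M,p}$ we have
$$\langle a,b\rangle_{Mp'}-\langle a,b\rangle_{Mp}=\theta_d\left(\gamma_{a,b}(\sigma_{p'}^2)-\gamma_{a,b}(\sigma_p^2)\right).$$
\end{prop}

\begin{proof}
Assume $p\neq p'$ and write $\gamma=\gamma_{a,b}$. Restriction to $F$ multiplies the pairing by $[F:\Q]$, which is prime to $3$, so we compute over $F$. We identify $W$, $W'$ and $\mu_3$ with $\F_3$, independently of $n$. Then $a$ and $b$ become homomorphisms $G_F\to\F_3$.

The group $G_F$ acts on the extension $0\to W'\to E'[3]\to W\to0$ through a homomorphism $\chi_n:G_F\to\Hom(W,W')=\F_3$. An automorphism of $E'$ of order $3$ acts non-trivially on $E'[3]$, but trivially on $W$ and $W'$. Hence $\chi_n-\chi_1$ is a fixed non-zero multiple of the Kummer character of $n$. In particular, $\kappa=\chi_{Mp'}-\chi_{Mp}$ is that multiple of the Kummer character of $p'/p$.

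A lift of $a$ to a cocycle with values in $E'[3]$ amounts to a cochain $u$ with $du=-\chi_n\cup a$. At each place $w$ of $F$ there is a local lift $u_w$ whose class lies in the Kummer image of $E'(F_w)$. By the Hasse principle for the Brauer group, there is also a global lift $u$. The Weil pairing definition of the Cassels--Tate pairing (see \cite[Chapter I, Proposition 6.9]{Mi} or \cite{vBF}) says that the pairing of $a$ and $b$ over $F$ is, up to a fixed sign,
$$\sum_w t_w,\qquad t_w=\inv_w\left((u-u_w)\cup b\right).$$
We use this notation for $n=Mp$, and write $u',u_w',t_w'$ for $n=Mp'$. Since $d(u'-u)=-\kappa\cup a$ and $d\gamma=a\cup b$, the cochain
$$z=(u'-u)\cup b-\kappa\cup\gamma$$
is a $2$-cocycle on $G_F$. Therefore $\sum_w\inv_w(z)=0$. We compare the local terms.
\begin{itemize}
\item Let $w$ lie above $\Sigma$. Then $\kappa$ vanishes at $w$, and the twisting map between the two curves is defined over $F_w$. We may take $u_w'=u_w$, and so $t_w'-t_w=\inv_w(z)$.
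\item Let $w$ lie outside $\Sigma$ and be prime to $pp'$. Then $u_w$, $u_w'$, $b$, $\kappa$ and $\gamma$ are unramified at $w$. The cocycle $z-(u'-u_w'-u+u_w)\cup b$ is thus inflated from $\widehat{\Z}$, so it is a coboundary. Again $t_w'-t_w=\inv_w(z)$.
\item Let $w$ divide $pp'$. Then $b$ vanishes at $w$, so $t_w=t_w'=0$, and $\gamma$ restricts to an unramified character. Hence $\inv_w(z)=-\inv_w(\kappa\cup\gamma)$, which is $\ord_w(p'/p)\gamma(\sigma_w)$ up to a fixed sign.
\end{itemize}
It follows that, up to a fixed sign,
$$\sum_w(t_w'-t_w)=\sum_{w\mid p'}\gamma(\sigma_w)-\sum_{w\mid p}\gamma(\sigma_w).$$
If $p$ splits completely in $F$, then $\gamma(\sigma_w)=\frac12\gamma(\sigma_p^2)$ for each $w\mid p$, by \eqref{gamma} and \eqref{conj}. Otherwise $p$ has residue degree $2$ and $\gamma(\sigma_w)=\gamma(\sigma_p^2)$. In both cases $\sum_{w\mid p}\gamma(\sigma_w)=\frac12[F:\Q]\gamma(\sigma_p^2)$. The same holds for $p'$, and the result follows.
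\end{proof}

Fix a conjugacy class $\mc{C}$ of $\Gal(F_M/\Q)$, and let $V$ be the space $V_{M,p}$ common to all $p$ with $\sigma_p\in\mc{C}$. Given $a_1,b_1,\ldots,a_k,b_k\in V$, we put $\Gamma=\theta_d\sum_i\gamma_{a_i,b_i}$. We define a function on $G_\Sigma$ by
$$\Phi(\sigma)=\left\{\begin{array}{ll}
e\left(\Gamma(\sigma^2)\right)&\mbox{if the image of $\sigma$ lies in $\mc{C}$}\\
0&\mbox{otherwise.}
\end{array}\right.$$

\begin{lem}\label{lemPhi}
Suppose that $\sum_ia_i\wedge b_i\neq0$ in $\bigwedge^2V$. Then there is a cubic extension $L/F_M$, Galois over $\Q$ and unramified outside $\Sigma$, such that $\Phi$ is a class function of mean zero on $G=\Gal(L/\Q)$. Every irreducible representation of $G$ has image of order at most $324\cdot9^k$.
\end{lem}

\begin{proof}
By \eqref{gamma} and \eqref{conj}, the restriction of $\Gamma$ to the subgroup fixing $F_M$ is a homomorphism which is invariant under conjugation. Let $L$ be the field it cuts out. Then $Z=\Gal(L/F_M)$ is central in $G$, and $\Gamma$ factors through $G$. By \eqref{conj}, $\Phi$ is a class function. For $\sigma,\tau\in\Gal(L/F)$, the commutator lies in $Z$, and \eqref{gamma} gives
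\begin{equation}\label{comm}
\Gamma(\sigma\tau\sigma^{-1}\tau^{-1})=\theta_d\sum_i\left(a_i(\tau)b_i(\sigma)-a_i(\sigma)b_i(\tau)\right).
\end{equation}
Restriction to $F$ is injective on $V$, so $G_F\to\Hom(V,W)$ is surjective. Hence \eqref{comm} is not identically zero, and $Z$ has order $3$. Since $\Phi(\sigma z)=e(2\Gamma(z))\Phi(\sigma)$ for $z\in Z$, the mean of $\Phi$ is zero.

Let $G_0$ be the subgroup of $\Gal(L/F)$ on which all the $a_i$ and $b_i$ vanish. It is normal in $G$, of index at most $4\cdot9^k$. It is central in $\Gal(L/F)$ by \eqref{comm}, and has exponent $3$ by \eqref{gamma}. By Clifford's theorem, the restriction to $G_0$ of an irreducible representation of $G$ involves at most four distinct characters. The image of $G_0$ therefore has order at most $81$.
\end{proof}

\section{The distribution of Frobenius elements in almost all $3$-extensions}\label{seccheb}

Let $X$ be large in terms of $d$, and put
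$$\LL=\log X,\qquad Y=\exp(\LL^{1/3}),\qquad\Delta=\exp(\LL^{1/10}),\qquad D=\LL^{1/100}.$$
Let $\mc{R}$ be the set of isomorphism classes of non-trivial irreducible Artin representations $\rho$ of $G_\Q$ such that $\rho(G_F)$ is a $3$-group and $\#\rho(G_\Q)\leq D$. We write $\chi_\rho$ for the character of $\rho$, and $\mf{r}(\rho)$ for the product of the primes at which $\rho$ ramifies. We call $\rho\in\mc{R}$ \emph{bad} if
$$\Big|\sum_{p\leq x,\ p\nmid\mf{r}(\rho)}\chi_\rho(\sigma_p)\Big|>\frac{x}{\Delta}\qquad\text{for some }x\in[Y,X].$$

\begin{lem}\label{small}
If $\rho$ is bad, then $\mf{r}(\rho)>\exp(\LL^{1/8})$.
\end{lem}

\begin{proof}
Let $L$ be the field cut out by $\rho\in\mc{R}$, with degree $n_L\leq D$ and discriminant $d_L$. Suppose $\mf{r}(\rho)\leq\exp(\LL^{1/8})$. By \cite[Proposition 6]{Se}, we have $\log|d_L|\leq n_L\log(n_L\mf{r}(\rho))\leq2D\LL^{1/8}$. Hence $\log Y\geq10n_L(\log|d_L|)^2$. In this range, the Chebotarev theorem of Lagarias and Odlyzko \cite[Theorem 1.3]{LO} holds for each conjugacy class and each $x\geq Y$ with error
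$$O\left(x^\beta+x\exp\left(-c_1\sqrt{(\log x)/n_L}\right)\right).$$
Here $c_1>0$ is absolute, and $\beta$ is a possible simple real zero of $\zeta_L$. By Stark \cite[Theorem 3]{St}, such a zero comes from a subfield of $L$ of degree at most $2$. This subfield lies in $F$, so $1-\beta\gg1$. Summing over the conjugacy classes, we see that $\rho$ is not bad.
\end{proof}

For the remaining representations we use Linnik's device of applying a large sieve to a high power of a sum over primes. In the setting of automorphic and Artin representations it goes back to Duke and Kowalski \cite{DK}; see also \cite{PTW,LOS}. We give the proof, since we need uniformity in $D$.

\begin{lem}\label{large}
Let $\exp(\LL^{1/8})\leq Q\leq X^2$. There are at most $Q^{1/2}$ bad representations with $\mf{r}(\rho)\leq Q$.
\end{lem}

\begin{proof}
Let $f_\rho$ be the completely multiplicative function with $f_\rho(p)=\chi_\rho(\sigma_p)$ if $p>4D^2$ and $p\nmid\mf{r}(\rho)$, and with $f_\rho(p)=0$ otherwise. Note that $|f_\rho(p)|^2\leq(\dim\rho)^2\leq D$. Let $U\geq3$. Since $e^{-n/U}\leq(U/n)^{1+1/\log U}$, we have
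\begin{equation}\label{diag}
\sum_n|f_\rho(n)|^2e^{-n/U}\ll U(1+\log U)^{2D}.
\end{equation}

Now let $\rho\neq\rho'$ lie in $\mc{R}$, with $\mf{r}(\rho),\mf{r}(\rho')\leq Q$. The image of $\rho\oplus\rho'$ is an extension of an elementary abelian $2$-group by a normal $3$-subgroup. Such a group is supersolvable, so its irreducible representations are monomial. As $\rho\otimes\bar\rho'$ has no trivial constituent, $L(s,\rho\otimes\bar\rho')$ is a product of $L$-functions of non-trivial Hecke characters, and is entire. Its degree is at most $D$, and its conductor is $Q^{O(D^3)}$ by the discriminant bound used above. The convexity bound gives
$$|L(s,\rho\otimes\bar\rho')|\leq Q^{O(D^3)}(2+|\mathrm{Im}\,s|)^D\qquad(\mathrm{Re}\,s\geq3/4).$$

The Dirichlet series $\sum f_\rho(n)\overline{f_{\rho'}(n)}n^{-s}$ is the product of this $L$-function and an Euler product. In $\mathrm{Re}\,s\geq3/4$, the factors of the latter are at most $2^D$ at the $O(D^2+\log Q)$ omitted primes, and are $\exp(O(D^2p^{-3/2}))$ elsewhere. The series is therefore holomorphic there and satisfies the same bound. Mellin inversion on the line $\mathrm{Re}\,s=3/4$ gives an absolute constant $C\geq1$ such that
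\begin{equation}\label{offdiag}
\Big|\sum_nf_\rho(n)\overline{f_{\rho'}(n)}e^{-n/U}\Big|\leq Q^{CD^3}U^{3/4}.
\end{equation}

Let $\mc{F}$ be a set of at most $Q$ such representations, and suppose $U\geq Q^{8CD^3}$. The norm of a Gram matrix is at most its largest absolute row sum. Thus \eqref{diag} and \eqref{offdiag} give, for all complex numbers $c_n$,
$$\sum_{\rho\in\mc{F}}\Big|\sum_{n\leq U}c_nf_\rho(n)\Big|^2\ll U(1+\log U)^{2D}\sum_{n\leq U}|c_n|^2.$$
Given $x\in[Y,X]$, take $j=\lceil8CD^3\log Q/\log x\rceil$ and $U=x^j$. Let $c_n$ be the number of ways of writing $n$ as an ordered product of $j$ primes up to $x$. Then $\sum c_n^2\leq j!\,x^j$, and so
$$\sum_{\rho\in\mc{F}}\Big|\sum_{p\leq x}f_\rho(p)\Big|^{2j}\ll j!\,x^{2j}(1+j\LL)^{2D}.$$
Suppose that $|\sum_{p\leq x}f_\rho(p)|\geq x/(2\Delta)$ for all $\rho\in\mc{F}$. Since $j\ll\LL$, we obtain $\#\mc{F}\leq\Delta^{3j}$. Moreover,
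$$j\log\Delta\ll\LL^{1/10}+\LL^{-1/5}\log Q=o(\log Q).$$
Hence $\#\mc{F}\leq Q^{1/4}$. In particular, the restriction $\#\mc{F}\leq Q$ may now be dropped.

Finally, a bad $\rho$ satisfies the above lower bound at one of the points $x=Y(1+1/(4D\Delta))^i$ in $[Y,X]$. There are $O(D\Delta\LL)$ such points, which is fewer than $Q^{1/4}$.
\end{proof}

We call a positive integer $M$ \emph{good} if no bad $\rho$ has $\mf{r}(\rho)\mid6dM$. Divisors of good integers are good. Let $\mc{E}$ be the set of $n\leq X$ which are not good, or have no prime factor above $Y$, or are divisible by the square of a prime above $Y$.

\begin{cor}\label{exc}
For any integer $1\leq A\leq D$, we have $\sum_{n\in\mc{E}}A^{\omega(n)}\ll X/\Delta$.
\end{cor}

\begin{proof}
By the two lemmas and dyadic summation, the number of $n\leq X$ which are not good is
$$\ll\sum_{\rho\text{ bad},\ \mf{r}(\rho)\leq 6|d|X}\frac{X}{\mf{r}(\rho)}\ll X\exp(-\tfrac12\LL^{1/8}).$$
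The other two conditions hold for $O(X\exp(-\frac12\LL^{2/3}))$ and $O(X/Y)$ integers, respectively. We conclude by the Cauchy--Schwarz inequality and the elementary bound
\begin{equation}\label{divisor}
\sum_{n\leq X}\frac{B^{\omega(n)}}{n}\leq(1+\LL)^B,
\end{equation}
valid for all integers $B\geq1$.
\end{proof}

\section{The moments of the $3$-Selmer group and the rank}\label{secmom}

For $n>1$, let $V(n)$ be the space of classes in $S(n)$ which are trivial at $P^+(n)$, and put $V(1)=0$. Let $m(n)$ be its dimension, and let $s(n)$ be the dimension of the radical of the restriction of $\langle\ ,\ \rangle_n$ to $V(n)$.

An alternating form $B$ on $V=\F_3^m$ whose radical has dimension $s$ satisfies
\begin{equation}\label{fourier}
3^{ks}=3^{-km}\sum_{a_1,b_1,\ldots,a_k,b_k\in V}e\Big(\sum_iB(a_i,b_i)\Big).
\end{equation}
Let $\mu_k(m)$ be the mean of $3^{ks}$ over all alternating forms on $V$. By orthogonality, it is the contribution to \eqref{fourier} of the terms with $\sum a_i\wedge b_i=0$. A given subspace of dimension $j$ lies in the radical with probability $3^{-jm+j(j+1)/2}$. Sorting the $k$-tuples in $V$ by the dimension of their span, we find
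$$\mu_k(m)=\sum_{j=0}^k\binom{k}{j}_33^{j(j+1)/2}\prod_{i=0}^{j-1}(1-3^{i-m}),$$
where $\binom kj_3$ is the Gaussian binomial coefficient. Put $\mu_k=\prod_{i=1}^k(1+3^i)$. The $q$-binomial theorem gives
\begin{equation}\label{mu}
\mu_k(m)\leq\mu_k\ll3^{k(k+1)/2},\qquad\mu_k(m)=\mu_k+O_k(3^{-m}).
\end{equation}

Let $k_0$ be the largest integer with $324\cdot9^{k_0}\leq D$, so that $k_0\asymp\log\log X$.

\begin{thm}\label{key}
Let $w$ be a function with $|w|\leq1$ such that $w(Mp)=w(Mp')$ whenever $p$ and $p'$ are $M$-equivalent. Uniformly for $0\leq k\leq k_0$, we have
$$\sum_{n\leq X}w(n)\left(3^{ks(n)}-\mu_k(m(n))\right)\ll X\Delta^{-1/2}.$$
\end{thm}

\begin{proof}
By \eqref{trivial}, each term is at most $\LL^{O(1)}3^{k\omega(n)}$ in absolute value. So by Corollary \ref{exc} we may discard any subset of $\mc{E}$. It thus suffices to sum over the integers $n=Mp$ with $M$ good and with $p$ in
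$$I_M=\left(\max(Y,P^+(M)),\,X/M\right].$$
Fix $M$ and a conjugacy class $\mc{C}$ of $\Gal(F_M/\Q)$. For $p\in I_M$ with $\sigma_p\in\mc{C}$, both $w(Mp)$ and $V=V(Mp)$ are independent of $p$. By \eqref{fourier},
$$3^{ks(Mp)}-\mu_k(\dim V)=3^{-k\dim V}\sum_{\sum a_i\wedge b_i\neq0}e\Big(\sum_i\langle a_i,b_i\rangle_{Mp}\Big).$$
By Proposition \ref{variation}, each term on the right is $\Phi(\sigma_p)$ times a root of unity independent of $p$.

By Lemma \ref{lemPhi}, we can write $\Phi=\sum c_\rho\chi_\rho$, where each $\rho$ lies in $\mc{R}$ and has $\mf{r}(\rho)\mid6dM$. Since $\sum|c_\rho|^2\leq1$, we have $\sum|c_\rho|\leq(\#G)^{1/2}\ll9^{\omega(M)}$. As $M$ is good, it follows that
$$\sum_{p\in I_M}\Phi(\sigma_p)\ll9^{\omega(M)}\frac{X}{M\Delta}.$$
There are $3^{2k\dim V}$ tuples and $O(81^{\omega(M)})$ classes $\mc{C}$. By \eqref{divisor}, the whole sum is therefore
$$\ll\LL^{O(1)}\frac X\Delta\sum_{M\leq X}\frac{3^{(k+6)\omega(M)}}{M}\ll\frac X\Delta\exp\left(O(D\log\LL)\right)\ll X\Delta^{-1/2}.\qedhere$$
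\end{proof}

The groups $H^1(\Q_p,W)$ have dimension at most $2$, so $V(n)$ has codimension at most $2$ in $S(n)$ for $n>1$. Hence $\dim R(n)\leq s(n)+2$. Taking $w=1$ and using \eqref{mu}, we obtain
\begin{equation}\label{Rmom}
\sum_{1<n\leq X}(\#R(n))^k\ll3^{k(k+5)/2}X\qquad(0\leq k\leq k_0).
\end{equation}
The same bound holds for $R'(n)$.

\begin{proof}[Proof of Theorem \ref{m3}]
We may assume that $X$ is large and $\nu\geq40$. If the corank is at least $\nu$, then by \eqref{corank} one of $R(n)$ and $R'(n)$ has dimension at least $\nu/2$. Take $k=\min(\lfloor\nu/4\rfloor,k_0)$. By \eqref{Rmom}, the number of such $n>1$ is
$$\ll3^{k(k+5-\nu)/2}X\leq3^{-k\nu/4}X.$$
This proves the bound. The statement about averages follows on summing over $\nu$.
\end{proof}

In what follows we use Shiu's bound \cite{Sh}: if $g$ is multiplicative with $0\leq g(p^e)\leq9$ for all prime powers $p^e$, then
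\begin{equation}\label{shiu}
\sum_{n\leq x}g(n)\ll\frac{x}{\log x}\exp\Big(\sum_{p\leq x}\frac{g(p)}p\Big)\qquad(x\geq2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{m1}]
We first allow any $d$ such that $-3d$ is a square. Then $E'$ has the form $y^2=x^3+(hn)^2$ for a fixed integer $h$, and $W'=\Z/3\Z$. Chan \cite[Theorem 1.2]{Ch} proved that, for every $k\geq1$,
\begin{equation}\label{chan}
\sum_{n\in\mc{D}(X)}\left((\#S'(n))^k-1\right)\ll_{k,\e}X\LL^{-1/3+\e}.
\end{equation}
She states this for $h=1$. The general case follows, because taking the cube-free part of $hn$ is injective on $\mc{D}(X)$.

Let $p\nmid6dM$. By Lemma \ref{local}, the class in $S(Mp)$ of a generator of $W'(\Q)$ spans $\mc{K}_p$. This class lies in the radical, since it comes from a rational point. So $S(Mp)$ is the direct sum of $V_{M,p}$ and a line in the radical. For cube-free $n\notin\mc{E}$, \eqref{sel3} and Lemma \ref{ratio} now give
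\begin{equation}\label{selE}
\#\Sel_3(E')=3^{1+s(n)}\#S'(n),\qquad m(n)=\dim S(n)-1\geq r(n)-O(1).
\end{equation}
The set $\mc{E}$ is negligible by Corollary \ref{exc}. By \eqref{shiu}, we have
\begin{equation}\label{msmall}
\sum_{n\in\mc{D}(X)}3^{-m(n)}\ll X\LL^{-1/3}.
\end{equation}

By \eqref{chan}, $S'(n)$ is non-zero for only $O(X\LL^{-1/3+\e})$ values of $n$. All moments of $\#S'(n)$ and of $3^{s(n)}$ are bounded. By H\"{o}lder's inequality, these values therefore contribute $O(X\LL^{-1/3+2\e})$ to the sum of any fixed power of $3^{s(n)}\#S'(n)$. Combining Theorem \ref{key} with \eqref{mu}, \eqref{selE} and \eqref{msmall}, we obtain
\begin{equation}\label{weighted}
\sum_{n\in\mc{D}(X)}w(n)\left(\#\Sel_3(E')\right)^k=3^k\mu_k\sum_{n\in\mc{D}(X)}w(n)+O_{k,\e}(X\LL^{-1/3+\e})
\end{equation}
for every $w$ as in Theorem \ref{key}.

Now take $d=-432$, so that $E'\simeq E'_N$. Equivalent primes are congruent modulo $9$. By \eqref{exact}, the root number is therefore an admissible function $w$. Each sign occurs for $\gg X$ cube-free integers, as we see from the square-free $N\equiv1$ and $N\equiv 4\bmod9$. This proves (1).

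For (2), let $w$ be the indicator function of the cube-free $N$ with root number $(-1)^\nu$ and $S'(N)=0$. It is admissible by \eqref{exact}, since $\dim S(Mp)=1+\dim V_{M,p}$. On its support, outside $\mc{E}$, we have $\dim\Sel_3(E'_N)=1+s(N)$ and $s(N)\equiv m(N)\equiv\nu\bmod2$. Take $k=k_0$, and let $J$ consist of the $k$ smallest non-negative integers $j\neq\nu$ with $j\equiv\nu\bmod2$. The polynomial
$$H(x)=\prod_{j\in J}\frac{x-3^j}{3^\nu-3^j}$$
has degree $k$, and the sum of the absolute values of its coefficients is $O_\nu(1)$. For $s\equiv\nu\bmod2$, it satisfies
$$H(3^s)=\mathbf{1}_{s=\nu}+O_\nu(3^{ks-k^2}).$$
Indeed, there is no error unless $s>\max J$, and $\sum_{j\in J}j\geq k^2-\nu$. Theorem \ref{key} and \eqref{mu} now give
$$\sum_{N\leq X}w(N)\mathbf{1}_{s(N)=\nu}=\sum_{N\leq X}w(N)\delta_{m(N)}(\nu)+O_\nu\left(X3^{-k(k-1)/2}+X\Delta^{-1/2}\right),$$
where $\delta_m(\nu)$ is the proportion of alternating forms on $\F_3^m$ with radical of dimension $\nu$. For $m\geq\nu$ of the same parity, we choose first the radical and then a non-degenerate form on the quotient, and obtain
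\begin{equation}\label{deltam}
\delta_m(\nu)=3^{-\nu(\nu-1)/2}\prod_{i=1}^\nu\frac{1-3^{\nu-m-i}}{1-3^{-i}}\prod_{i=1}^{(m-\nu)/2}(1-3^{1-2i}).
\end{equation}
Hence $\delta_m(\nu)=\delta(\nu)+O_\nu(3^{-m})$ for $m\equiv\nu\bmod 2$, and (2) follows from \eqref{chan} and \eqref{msmall}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corsha}]
Take $d=-432$. By \eqref{sel3} and \eqref{exact}, for all but finitely many cube-free $N$ we have
$$\dim\Sha(C_N)[3]=r(N)-t(N)-1-\rank(C_N)+\dim S'(N)+\dim R'(N).$$
Since $R'(N)\subset S'(N)$, the claim follows from Theorem \ref{m3}, \eqref{chan} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{m4}]
Take $d=-432$, so that $F=\Q(\sqrt{-3})$. Exactly one of the classes $q\equiv2,5,8\bmod9$ has $t(Mq)=1$, so both root numbers occur with positive density by \eqref{exact}.

Fix an $M$-equivalence class of primes $q\equiv2\bmod3$ with root number $-1$. Let $V\subset S(Mq)$ and $V'\subset S'(Mq)$ be the spaces of classes trivial at $q$. We saw that $S(Mq)$ is the sum of $V$ and a line in the radical. By Lemma \ref{local} we have $\mc{K}_q'=0$, so $V'=S'(Mq)$. By \eqref{exact}, $\dim V+\dim V'$ is odd.

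The spaces $V$ and $V'$ restrict to different eigenspaces of $\Hom(G_F,\F_3)$ for complex conjugation. Hence $G_F$ surjects onto $\Hom(V,W)\oplus\Hom(V',W')$. Given a non-zero element of $\bigwedge^2V\oplus\bigwedge^2V'$, take for $\Gamma$ the sum of the functions attached to its two components. The sum of the two expressions \eqref{comm} is not identically zero, so the proof of Lemma \ref{lemPhi} shows that the corresponding class function has mean zero. By Proposition \ref{variation} and the Chebotarev theorem, the pair of Cassels--Tate forms on $V$ and $V'$ is thus equidistributed among all pairs of alternating forms.

By \eqref{deltam}, we have $\delta_m(0)\geq\delta(0)$ for even $m$ and $\delta_m(1)\geq\delta(1)$ for odd $m$. So the two radicals have total dimension one for a proportion at least $\delta(0)\delta(1)=0.612\ldots$ of the primes in the class. For these primes the corank is at most one by \eqref{corank}, and it is odd by the $3$-parity theorem \cite{DD}.
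\end{proof}

\section{The average order of the $3$-Selmer group in the other families}\label{secav}

The case of Theorem \ref{m2} in which $d$ is a square is \eqref{weighted}, applied to $-27d$ with $k=1$ and $w=1$. We now assume that $d$ is not a square. Let $\eta\neq 1$ and $\eta'$ be the characters by which $G_\Q$ acts on $W$ and $W'$. For cube-free $n$, Lemma \ref{ratio} gives
$$\#S(n)=\lambda(n)3^{\tau(n)}\#S'(n),\qquad\tau(n)=\sum_{p\mid n,\ p\nmid6d}\frac{\eta'(p)-\eta(p)}2,$$
where $\lambda(n)\asymp1$. Let $\alpha$ be the mean of $3^{\tau(p)}$ over the primes. Then $\alpha=2$ if $-3d$ is a square, and $\alpha=4/3$ otherwise. We first show that $S'(n)$ is usually trivial, even with the weight $3^{\tau(n)}$.

\begin{lem}\label{dual}
We have
$$\sum_{n\in\mc{D}(X)}3^{\tau(n)}\left(\#S'(n)-1\right)\ll X\LL^{\alpha-1-1/10}.$$
\end{lem}

\begin{proof}
We must count pairs $(n,b)$ with $0\neq b\in S'(n)$, with weight $3^{\tau(n)}$. By Corollary \ref{exc}, we may assume $n\notin\mc{E}$.

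Let $f$ be the product of the primes $\ell\nmid6d$ at which $b\in H^1(\Q,W')$ ramifies. These primes satisfy $\eta(\ell)=1$. A given $f$ arises from $O(2^{\omega(f)})$ classes $b$, since there are two possibilities for the restriction to inertia at each $\ell\mid f$. Let $f_1$ be the product of those $\ell\mid f$ which split completely in $F$. Then $\tau(f)-\omega(f_1)=-\omega(f)$. Define a multiplicative function by
$$g_b(p^e)=\left\{\begin{array}{ll}
1&\mbox{if $p\mid6df$}\\
3^{\tau(p)}&\mbox{if $p\nmid6df$ and $\res_p(b)=0$}\\
0&\mbox{otherwise.}
\end{array}\right.$$
If $b\in S'(n)$, then $n=fh$ for an integer $h$, and Lemma \ref{local} gives $3^{\tau(n)}=3^{\tau(f)}g_b(h)$.

The class $b$ is trivial at every prime $p\nmid 6df$ with $\eta'(p)=-1$. In each class of $\Gal(F/\Q)$ with $\eta'=1$, it is trivial at one third of the primes. Thus $g_b(p)$ has mean $1/3$ on the primes with $\eta(p)=1$, and mean $1$ on the others. It is given by a class function on a Galois group of order at most $12$. So if $f$ is good, then
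\begin{equation}\label{gb}
\sum_{p\leq x}\left(g_b(p)-\tfrac23\right)\ll x/\Delta\qquad(Y\leq x\leq X).
\end{equation}

Consider first the pairs with $P^+(h)\leq Y$. We keep only the bound $O(2^{\omega(f)})$ for the number of classes $b$. Their contribution is then bounded by the sum of a multiplicative function of $n$ whose value at a prime $p\nmid6d$ is
$$3^{\tau(p)}\left(2\cdot\mathbf{1}_{\eta(p)=1}+\mathbf{1}_{p\leq Y}\right).$$
The first term has mean $\alpha/2$ in both cases. By \eqref{shiu}, the contribution is
\begin{equation}\label{part1}
\ll X\LL^{\alpha/2-1}(\log Y)^\alpha=X\LL^{5\alpha/6-1}.
\end{equation}

For the other pairs, write $h=h'p$ with $p=P^+(h)>Y$, and fix $b$ and $h'$. Then $fh'$ is good and prime to $p$. The prime $p$ lies in $I=(\max(Y,P^+(h')),x]$, where $x=X/(fh')$. By Lemma \ref{local}, the local condition at each $\ell\mid f_1$ confines $p$ to one coset of the cubes modulo $\ell$. The cubic Dirichlet characters modulo $f_1$ lie in $\mc{R}$ and are not bad. Using \eqref{gb}, we see that the sum of $g_b(p)\leq3$ over the permitted primes is
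$$\ll3^{-\omega(f_1)}\#\{p\in I\}+\frac x\Delta\ll3^{-\omega(f_1)}\sum_{p\in I}g_b(p)+\frac x\Delta.$$
The terms $x/\Delta$ contribute $X\LL^{O(1)}/\Delta$ in all. What remains is
\begin{equation}\label{remain}
\ll\sum_b3^{-\omega(f)}\sum_{h\leq X/f}g_b(h),
\end{equation}
where $b$ runs over the non-zero classes for which $f$ is good and $f\leq X/Y$.

We apply \eqref{shiu} to the inner sum. For $p>Y$ we use \eqref{gb}, and for $p\leq Y$ we use $g_b(p)\leq3^{\tau(p)}+\mathbf{1}_{p\mid f}$. Since $\exp(\sum_{p\mid f}1/p)\ll\log\LL$, the inner sum is
$$\ll\frac Xf\left(\log\frac Xf\right)^{-1/3}(\log Y)^{\alpha-2/3}\log\LL.$$
By \eqref{shiu} again, the sum of $(2/3)^{\omega(f)}$ over the relevant $f\leq x$ is $O(x(\log2x)^{-2/3})$. The integral $\int_0^{\LL}t^{-2/3}(\LL-t)^{-1/3}dt$ is a constant, so partial summation shows that \eqref{remain} is
\begin{equation}\label{part2}
\ll X\LL^{\alpha/3-2/9}\log\LL.
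\end{equation}
As $\alpha\geq4/3$, the exponents of $\LL$ in \eqref{part1} and \eqref{part2} are at most $\alpha-1-1/9$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{m2}]
Since $R'(n)\subset S'(n)$, \eqref{sel3} gives
$$\#W'(\Q)\,\#\Sel_3(E)=\lambda(n)3^{\tau(n)}+O\left(3^{\tau(n)}(\#S'(n)-1)\#R'(n)\right).$$
By \eqref{Rmom}, the number of $n\leq X$ with $\#R'(n)>\LL^{1/20}$ is $O_A(X\LL^{-A})$ for every $A$. By \eqref{trivial} and the Cauchy--Schwarz inequality, these $n$ contribute $O(X)$ to the sum of the error terms. By Lemma \ref{dual}, the others contribute $O(X\LL^{\alpha-1-1/20})$.

It remains to sum $\lambda(n)3^{\tau(n)}$. Write $n=n_0n_1$ with $n_0\mid(6d)^2$ and $n_1$ prime to $6d$. For fixed $n_0$, the positive function $\lambda(n_0n_1)$ is a linear combination of Dirichlet characters $\psi(n_1)$ with $\psi^3=1$, in which the trivial character has positive coefficient. The field $F$ is linearly disjoint from every cubic field, so $\psi(p)3^{\tau(p)}$ has mean zero when $\psi\neq1$. The Selberg--Delange method \cite[Chapter II.5]{Te} now gives
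$$\sum_{n\in\mc{D}(X)}\lambda(n)3^{\tau(n)}\sim cX\LL^{\alpha-1}$$
for some $c>0$ depending on $d$. This completes the proof.
\end{proof}

\appendix

\section{Local conditions, Tamagawa ratios and root numbers}

The facts in this appendix are standard. We keep the notation of Section \ref{secct}. The two lemmas also hold with the primed and unprimed objects interchanged.

\begin{lem}\label{local}
Let $p\nmid6d$ be a prime with $3\nmid\ord_p(n)$.
\begin{enumerate}
\item The points of $E[3^\infty]$ fixed by inertia at $p$ are those of $W$.
\item The Kummer map gives an isomorphism $H^0(\Q_p,W')\to\mc{K}_p$, and every non-zero class in $\mc{K}_p$ is ramified.
\item If $p$ splits completely in $F$, then multiplying $n$ by a $p$-adic unit which is not a cube replaces the line $\mc{K}_p$ by a different line.
\end{enumerate}
\end{lem}

\begin{proof}
The curve $E_{d,1}$ has good reduction at $p$. So inertia acts on $E[3^\infty]$ through the full group $\mu_3$ of automorphisms, whose fixed points form $W$. This proves (1), and shows that $E$ and $E'$ have additive reduction.

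Hence $E'(\Q_p)$ is the product of $E'(\Q_p)[3^\infty]=H^0(\Q_p,W')$ and a uniquely $3$-divisible group. A preimage under $\phi$ of a non-zero point of $W'$ lies in $E[3]\setminus W$, and so is moved by inertia. This proves (2).

In case (3), it follows that $\mc{K}_p$ is spanned by the ramified character through which the decomposition group acts on $E[3]$. The change in $n$ adds a non-zero unramified character to it.
\end{proof}

\begin{lem}\label{ratio}
For cube-free $n$, we have $\#S(n)/\#S'(n)=\lambda(n)3^{\tau(n)}$, where
$$\tau(n)=\sum_{p\mid n,\ p\nmid6d}\left(\dim H^0(\Q_p,W')-\dim H^0(\Q_p,W)\right)$$
and $\lambda(n)>0$ depends only on the classes of $n$ in $\Q_p^\times/\Q_p^{\times3}$ for $p\mid6d$.
\end{lem}

\begin{proof}
The formula of Cassels, in the form given by Greenberg and Wiles \cite[Theorem 8.7.9]{NSW}, reads
$$\frac{\#S(n)}{\#S'(n)}=\frac{\#W(\Q)}{\#W'(\Q)}\prod_v\frac{\#\mc{K}_v}{\#H^0(\Q_v,W)}.$$
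The factors at the primes not dividing $6dn$ are $1$. The factors at the other primes not dividing $6d$ are given by Lemma \ref{local}.
\end{proof}

For $d=-432$ and cube-free $N$, the factors at $2$ and $3$ are known, and so is the root number. We have
\begin{equation}\label{exact}
\dim S(N)-\dim S'(N)=r(N)-t(N),\qquad\epsilon(C_N/\Q)=(-1)^{r(N)-t(N)-1}.
\end{equation}
For the first formula see \cite[Section 3]{Ke} or \cite[Theorem 1.1]{Ch}, and for the second see \cite{ZK}.

\end{document}
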